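# The Removable Pair Conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Removable Pair Conjecture asserts that every finite poset with at least three points contains two points whose removal lowers the dimension by at most one. We disprove it. For every sufficiently large $d$ we construct a poset of height three and dimension $d$ in which removing any two points lowers the dimension to $d-2$. Height three is the least possible.

## 1. Introduction

All posets are finite. A *realizer* of a poset $P$ is a family of linear extensions whose intersection is $P$. The *dimension* $\dim P$ is the least size of a realizer. Hiraguchi [5] proved that removing one point lowers the dimension by at most one. A pair of distinct points is *removable* if removing both lowers the dimension by at most one.

**Removable Pair Conjecture.** *Every poset with at least three points has a removable pair.*

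The conjecture is attributed to Trotter, or to Bogart and Trotter, in 1971. It appeared in print in [11]; see [12, p. 26], and see [1] for its history. It is listed as open in [10], and to our knowledge it has remained so. The main previous results are these.

* An incomparable pair consisting of a minimal and a maximal point is removable (see [12, Chapter 1]). Hence the conjecture holds for height at most two.
* Trotter [13] proved it for interval orders.
* Biró, Hamburger and Pór [1] proved its analogue for fractional dimension. Kim et al. [8] proved its analogue for local dimension in height two.
* In the negative direction, Reuter [9], and then Kierstead and Trotter [7], gave posets in which a particular critical pair is not removable.

We construct posets in which no pair is removable.

**Theorem 1.** *For every sufficiently large integer $d$ there is a poset $P$ of height three, with at most $300d^3$ points, such that $\dim P=d$ and*
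$$\dim\bigl(P-\{p_1,p_2\}\bigr)=d-2\qquad\text{for all distinct }p_1,p_2\in P.$$

The disproof is self-contained. Hiraguchi's theorem is used only to turn our two inequalities into equalities. We have not optimized any constants.

**Method.** We start from the idea that Biró, Hamburger, Kierstead, Pór, Trotter and Wang [2, Section 5] used for random bipartite posets, building on [4]. They fix a candidate realizer before seeing the poset. It is a family of short words, each consisting of a private first letter followed by a column of a generalized latin rectangle. The prefixes of the words determine which incomparable pairs are reversed.

We fix many such families, one for each *mode*, and then build the poset to fit them. A valid mode names two points of the poset. Its $m=d-2$ words, suitably extended, realize the poset with those two points removed. Most of our words have the form used in [2], and the latin property lets us avoid the removed points.

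Conversely, from any realizer of size $m+1$ we decode a mode and show that it leads to a contradiction. The points that enforce this decoding must have names too. This is possible because $O(\log m)$ bits suffice to name polynomially many points.

Two other ingredients are classical: encoding constraints in a dimension problem, as in Yannakakis [14], and set systems with small pairwise intersections, as in [3, 6].

## 2. Three-level posets

A *side* is a sign $\varepsilon\in\{-,+\}$. Take disjoint nonempty sets $X^-,M,X^+$, and sets $I^\varepsilon(z)\subseteq X^\varepsilon$ for each $z\in M$. They define a *three-level poset* whose strict relations are:

* $x<y$ for all $x\in X^-$ and $y\in X^+$;
* $x<z$ for $z\in M$ and $x\in X^-\setminus I^-(z)$;
* $z<y$ for $z\in M$ and $y\in X^+\setminus I^+(z)$.

A *task on side $\varepsilon$* is a pair $(x,z)$ with $z\in M$ and $x\in I^\varepsilon(z)$. A linear extension *serves* this task if it puts $z$ below $x$ (for $\varepsilon=-$) or above $x$ (for $\varepsilon=+$). We use two rules throughout.

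**(R1)** If one linear extension serves $(x,z)$ and $(x',z')$ on side $\varepsilon$, then $x\in I^\varepsilon(z')$ or $x'\in I^\varepsilon(z)$.

**(R2)** No linear extension serves tasks of the same $z\in M$ on both sides.

If (R1) failed on side $-$, the extension would contain the cycle $z<x<z'<x'<z$. Side $+$ is dual. Rule (R2) holds because $X^-$ lies entirely below $X^+$.

A *word* is a sequence of distinct letters. We identify a prefix of a word with its set of letters.

**Lemma 2.** *Let $Q$ be a three-level poset with $|M|\ge2$. Suppose that for each side $\varepsilon$:*

*(a) for all distinct $x,x'\in X^\varepsilon$, some $I^\varepsilon(z)$ contains $x$ but not $x'$;*

*(b) $I^\varepsilon(z)\not\subseteq I^\varepsilon(z')$ for all distinct $z,z'\in M$.*

*For each $u$ in a set $U$ and each side $\varepsilon$, let $W_u^\varepsilon$ be a word on $X^\varepsilon$. Suppose each $z\in M$ has disjoint sets $A^-(z),A^+(z)\subseteq U$ such that $I^\varepsilon(z)$ is a union of prefixes of words $W^\varepsilon_u$ with $u\in A^\varepsilon(z)$. Then $\dim Q\le|U|$.*

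*Proof.* For $u\in U$, define a linear order $L_u$ as follows. Put $X^-$ below $X^+$. Order $X^-$ so that, read downwards, it begins with $W_u^-$. Order $X^+$ so that, read upwards, it begins with $W_u^+$. Then insert each $z\in M$:

* If $u\in A^-(z)$, put $z$ just below the longest prefix of $W_u^-$ contained in $I^-(z)$.
* If $u\in A^+(z)$, put $z$ just above the longest prefix of $W_u^+$ contained in $I^+(z)$.
* Otherwise, or if that prefix is empty, put $z$ between $X^-$ and $X^+$.

Break ties arbitrarily. Each $L_u$ is a linear extension, and every task is served by some $L_u$.

We check that every incomparable pair occurs in both orders. By (b), each $z$ has tasks on both sides. So $z$ lies above $X^-$ in some $L_u$ and below $X^+$ in another. This deals with incomparable pairs in different levels.

For distinct $x,x'\in X^-$, take $z$ as in (a). An extension serving $(x,z)$ has $x'<z<x$. The argument for $X^+$ is dual. For distinct $z,z'\in M$, take $x\in I^-(z)\setminus I^-(z')$. An extension serving $(x,z)$ has $z<x<z'$. ∎

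## 3. The construction

Let $m$ be sufficiently large, and put
$$k=\lceil3\log_2m\rceil+8,\qquad q=\lfloor\sqrt m\rfloor,\qquad r=\lfloor m/13\rfloor,\qquad \kappa=10^5 .$$

### 3.1. Modes, colours and words

A *mode* is a bit string
$$\mu=(\nu_1,\nu_2,\iota,\theta)\in\{0,1\}^k\times\{0,1\}^k\times\{0,1\}^k\times\{0,1\}^3 .$$
A *literal* $\ell$ states that a specified bit of the mode has a specified value. Its negation is $\bar\ell$. There are $6k+6$ literals. A *condition* is a set of literals, and it *holds* in $\mu$ if all of them are true in $\mu$.

Fix a set $H$ of $q$ *indices*. Let $U$ be the following set of $m$ *colours*:

* a *switch* $(h,\ell)$ for each $h\in H$ and each literal $\ell$;
* a *wire* $(h,\ell,a)$ for each $h\in H$, each literal $\ell$ and each $a\in[25]$;
* a *bridge* $b_a$ for each $a\in[25]$;
* a *service colour* $(j,c)$ for each $j\in[12]$ and $c\in\mathbb Z_r$, said to belong to side $-$ if $j\le6$ and to side $+$ otherwise;
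* enough *idle* colours to bring the total to $m$.

The first three kinds number $O(kq)=o(m)$, so this is possible.

The alphabet $V$ consists of the following distinct *letters*:

* a *seal* $s_u$ for each colour $u$;
* a *tag* $t_u$ for each switch or wire $u$;
* the letters $h$ and $o_h$ for each $h\in H$;
* a letter $e_a$ for each $a\in[25]$.

The switches and wires with first coordinate $h$ are said to *have index $h$*. So are their seals and tags, and the letters $h$ and $o_h$. Nothing else has an index.

Since $|V|=m+o(m)\le14r$, we may identify $V$ with a subset of $\{0,\dots,13\}\times\mathbb Z_r$. For a service colour $u=(j,c)$, let
$$\Lambda_u=V\cap\{(i,c+ij):0\le i\le13\}.$$
Each letter lies in exactly one of these sets for each $j$. Two distinct sets share at most one letter, because $(i-i')(j-j')\not\equiv0\pmod r$ when $i\ne i'$, $j\ne j'$ and $r>143$. These sets play the role of the columns of a generalized latin rectangle.

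For each mode $\mu$, define a word $W_u(\mu)$ for every colour $u$. For switches and wires it is given by this table.

| colour $u$ | $\ell$ true in $\mu$ | $\ell$ false in $\mu$ |
|---|---|---|
| switch $(h,\ell)$ | $t_u,\ o_h,\ h,\ s_u$ | $t_u,\ h,\ o_h,\ s_u$ |
| wire $(h,\ell,a)$ | $t_u,\ e_a,\ o_h,\ s_u$ | $t_u,\ o_h,\ e_a,\ s_u$ |

The other words do not depend on $\mu$.

* The bridge $u=b_a$ has the word $e_a,s_u$.
* An idle colour $u$ has the word $s_u$.
* A service colour $u$ has the word $s_u$ followed by $\Lambda_u\setminus\{s_u\}$ in a fixed order.

Let $D_u$ be the set of letters of $W_u(\mu)$, and let $C_u$ be the prefix ending at $s_u$. Neither set depends on $\mu$. We have $|D_u|\le15$, and $s_u$ is the only seal in $C_u$.

**Lemma 3.** *Let $\varepsilon$ be a side, $u\in U$, $y\in V$, and $S\subseteq V\setminus\{y\}$ with $|S|\le2$. Then some service colour $v\ne u$ of side $\varepsilon$ satisfies $y\in D_v$ and $D_v\cap S=\emptyset$.*

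*Proof.* Six service colours $v$ of side $\varepsilon$ have $y\in\Lambda_v$. Each letter of $S$ lies in $\Lambda_v$ for at most one of them and equals $s_v$ for at most one. Together with $u$, this excludes at most five. ∎

### 3.2. Points and their names

Let $X^\varepsilon=\{x^\varepsilon:x\in V\}$ be a copy of $V$. When the side is specified, we identify $X^\varepsilon$ with $V$. Let $M$ be the set of $k$-bit strings with first bit $1$. The ground set of $P$ is $X^-\cup M\cup X^+$. It has at most $256m^3+3m$ points.

Each point of $M$ is its own *name*. Name the points of $X^-\cup X^+$ by the $k$-bit expansions of $0,\dots,2|V|-1$, all of which have first bit $0$. The unused strings form the integer interval $[2|V|,2^{k-1})$. Partition this interval into at most $k$ dyadic intervals.

The following $O(k)$ conditions are called *errors*:

1. $\nu_i$ lies in a specified one of these dyadic intervals, for a specified $i\in\{1,2\}$;
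2. $\iota$ is the zero string;
3. bit $j$ of $\iota$ is $1$, and bit $j$ of both $\nu_1$ and $\nu_2$ is $\beta$, for specified $j$ and $\beta$;
4. $\theta$ and the last three bits of $\nu_i$ both equal $c$, for specified $i$ and $c\in\{0,1\}^3$.

A mode is *valid* if no error holds. In a valid mode, $\nu_1$ and $\nu_2$ name two distinct points, called the *selected* points, and neither name ends in $\theta$.

Every pair of distinct points is selected by some valid mode. Indeed, let $\iota$ mark a single position where their names differ, and choose $\theta$ different from both endings.

### 3.3. Roles

A *family* is a set of eight points of $M$ that agree except in their last three bits. There are $2^{k-4}\ge16m^3$ families. Each family receives two sets $B^-,B^+\subseteq V$, called its *bases*. We devote one family to each role below. Any base not specified is empty.

**Anchors.** For each ordered pair of distinct colours $u,v$, take $B^-=C_u$ and $B^+=C_v$.

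**Guards.** For each side $\varepsilon$ and each switch or wire $u$, take $B^\varepsilon=\{t_u\}$.

**Relays.** For each side $\varepsilon$ and each wire $(h,\ell,a)$, take
$$B^\varepsilon=\{t_{(h,\ell)},\ t_{(h,\ell,a)},\ o_h\}.$$

**Clauses.** For each $a\in[25]$, literal $\ell$, indices $h,h'$ and sides $\varepsilon,\varepsilon'$, start with $B^-=B^+=\{e_a\}$. Add $t_{(h,\ell,a)}$ to $B^\varepsilon$, and add $t_{(h',\bar\ell,a)}$ to $B^{\varepsilon'}$. Here $h=h'$ and $\varepsilon=\varepsilon'$ are allowed.

**Separators.** For each service colour $u$ of side $-$ and each service colour $v$ of side $+$, take $B^-=D_u$ and $B^+=D_v$.

**Alarms.** For each error, take $m+2$ families with empty bases.

**Rivals.** Take one family for each triple $(\varepsilon,u,\alpha)$, where $\varepsilon$ is a side, $u\in U$, and $\alpha=(\alpha_1,\alpha_2)\in(X^-\cup X^+\cup\{*\})^2$. For each side $\delta$, write
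$$S^\delta=\{x\in V:x^\delta\in\{\alpha_1,\alpha_2\}\}.$$
The bases are chosen using Lemma 3.

* For each $y\in D_u\setminus S^\varepsilon$, choose a service colour $v$ of side $\varepsilon$ with $y\in D_v$ and $D_v\cap S^\varepsilon=\emptyset$. Let $B^\varepsilon$ be the union of these sets $D_v$.
* For each $y\in S^{-\varepsilon}$, choose a service colour $v\neq u$ of side $-\varepsilon$ with $y\in D_v$. Let $B^{-\varepsilon}$ be the union of these sets $D_v$.

There are $2m(2|V|+1)^2=(8+o(1))m^3$ rival roles and $O(m^2)$ other roles, so there are enough families. The remaining families have empty bases. Every base has at most $15^2=225$ letters.

**Lemma 4.** *For every family and every mode $\mu$, there are disjoint sets $A^-,A^+\subseteq U$ such that each $B^\delta$ is a union of nonempty prefixes of the words $W_v(\mu)$, one for each $v\in A^\delta$. For a rival family $(\varepsilon,u,\alpha)$ we may also require $u\notin A^{-\varepsilon}$.*

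*Proof.* This is immediate from the definitions, except for relays and clauses.

For a relay, exactly one of the switch $(h,\ell)$ and the wire $(h,\ell,a)$ has second letter $o_h$. Use the first two letters of that word and the first letter of the other.

For a clause, exactly one of its two wires has second letter $e_a$. Use the first two letters of that word on the side containing its tag. On the opposite side, obtain $e_a$ from the bridge $b_a$. Obtain the remaining tag from the other wire. ∎

### 3.4. Codes

We now give the points of $M$ *codes*. A code is a $\kappa$-element set $K\subseteq H$, attached to one side of one point. It comes with a condition $\gamma$, its *trigger*, and it is *active* in a mode if $\gamma$ holds. The codes are as follows.

* Every $z\in M$ has two *name codes* on each side, with triggers $\nu_1=z$ and $\nu_2=z$.
* Every alarm has one extra code on side $-$, triggered by its error.
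* Every rival $z$ in the family $(\varepsilon,u,\alpha)$ has one extra code on side $\varepsilon$. Its trigger says that $\theta$ equals the last three bits of $z$. For $i=1,2$, it also says that $\nu_i$ is the name of $\alpha_i$ if $\alpha_i\neq *$, and that $\nu_i$ has first bit $1$ if $\alpha_i=*$.

Call an index *forbidden* for a family if it is the index of a letter in $B^-\cup B^+$. For a rival family $(\varepsilon,u,\alpha)$, also forbid the indices of the letters in $S^\varepsilon$. Each family has at most $452$ forbidden indices. We choose the codes so that:

**(K1)** All codes within one family, on both sides, are pairwise disjoint and avoid the forbidden indices of that family.

**(K2)** Any two codes from different families share at most $12$ indices.

To see that this is possible, choose the at most $40$ codes of each family uniformly at random subject to (K1), independently for different families. Two given codes from different families share at least $13$ indices with probability at most
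$$\binom{\kappa}{13}\Bigl(\frac{\kappa}{q-452}\Bigr)^{13}=O(m^{-13/2}).$$
There are $O(m^6)$ pairs of codes, so (K2) holds with positive probability.

For $z\in M$ with bases $B^-,B^+$, define
$$I^\varepsilon(z)=B^\varepsilon\ \cup\ \bigcup_{(K,\gamma)}\Bigl(K\cup\{t_{(h,\ell)}:h\in K,\ \ell\in\gamma\}\Bigr),$$
where the union runs over the codes $K$ of $z$ on side $\varepsilon$, with their triggers $\gamma$. **This defines the three-level poset $P$.**

It has the following properties.

**(P1)** The letters of $I^\varepsilon(z)\setminus B^\varepsilon$ are elements of $H$ and tags of switches, and their indices are not forbidden. A letter outside $B^\varepsilon$ belongs to $I^\varepsilon(z)$ for at most one member $z$ of the family.

**(P2)** Suppose $h$ lies in a code of $z$ on side $\varepsilon$ with trigger $\gamma$. Then the letters of index $h$ in $I^\varepsilon(z)$ are exactly $h$ and the tags $t_{(h,\ell)}$ with $\ell\in\gamma$.

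**(P3)** If $K$ is a code of $z$ and $z'\ne z$, then $|K\cap I^\varepsilon(z')|\le225+3\cdot12=261$.

**(P4)** A rival $z$ in the family $(\varepsilon,u,\alpha)$ satisfies
$$D_u\setminus S^\varepsilon\subseteq I^\varepsilon(z),\qquad S^\varepsilon\cap I^\varepsilon(z)=\emptyset,\qquad S^{-\varepsilon}\subseteq I^{-\varepsilon}(z).$$

**(P5)** For each side $\varepsilon$ and all distinct $x,x'\in V$, at least seven points $z$ have $x\in I^\varepsilon(z)$ and $x'\notin I^\varepsilon(z)$. For all $x,y\in V$, some $z$ has $x\in I^-(z)$ and $y\in I^+(z)$.

Properties (P1)–(P4) follow directly from the definitions, (K1) and (K2). For (P5), apply Lemma 3 and (P1) to the separators.

By (P1), each $I^\varepsilon(z)$ contains at most $225$ seals. In particular it is a proper subset of $V$, so $P$ has height three.

### 3.5. The active codes of a valid mode

Let $\mu$ be a valid mode selecting $p_1,p_2$. Put $\alpha_i=*$ if $p_i\in M$, and $\alpha_i=p_i$ otherwise. Then $S^\varepsilon$ is the set of selected letters on side $\varepsilon$.

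Let $\rho_u^\varepsilon$ be the member of the rival family $(\varepsilon,u,\alpha)$ that ends in $\theta$. Since $\mu$ is valid, none of these $2m$ rivals is selected. The active codes are exactly:

* the extra code of each $\rho^\varepsilon_u$;
* one name code on each side of each selected point of $M$.

## 4. Removing two points

**Proposition 5.** *For all distinct $p_1,p_2\in P$, we have $\dim(P-\{p_1,p_2\})\le m$.*

*Proof.* We apply Lemma 2 to $Q=P-\{p_1,p_2\}$. Its hypothesis (a) follows from (P5). For (b), a name code of $z$ on side $\varepsilon$ has at least $\kappa-261>2$ letters outside $I^\varepsilon(z')$, by (P3).

Take a valid mode $\mu$ selecting $p_1,p_2$. Form $W_u^\varepsilon$ from $W_u(\mu)$ by deleting the letters of $S^\varepsilon$ and then appending the extra code of $\rho_u^\varepsilon$ in any order. The indices of all letters in $D_u\cup S^\varepsilon$ are forbidden for this rival. So the result is a word on $V\setminus S^\varepsilon$. Every prefix of $W_u(\mu)$, with $S^\varepsilon$ deleted, is a prefix of $W^\varepsilon_u$.

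Fix $z\in M\setminus\{p_1,p_2\}$. We express each set $I^\varepsilon(z)\setminus S^\varepsilon$ as a union of prefixes, ignoring deleted letters throughout.

1. For the bases, use the prefixes and colours given by Lemma 4.
2. For each code $K$ of $z$ on side $\varepsilon$, with trigger $\gamma$, use on side $\varepsilon$ all switches $(h,\ell)$ with $h\in K$ and $\ell\in\gamma$. Their first letters supply the tags. If the code is inactive, some $\ell\in\gamma$ is false, and the prefixes $\{t_{(h,\ell)},h\}$ also supply $K$.
3. If $z$ has an active code, then $z=\rho^\varepsilon_u$ for some $\varepsilon$ and $u$, and the code is its extra code. Use the whole word $W_u^\varepsilon$. It contains this code, and it is contained in $I^\varepsilon(z)$ by (P4).

It remains to check that no colour is used for $z$ on both sides. For the colours in steps 1 and 3, this is Lemma 4. Any switch among those colours has a forbidden index, so it is not used in step 2. Finally, the switches used on opposite sides in step 2 have different indices, by (K1).

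Lemma 2 now gives $\dim Q\le m$. ∎

## 5. The lower bound

**Proposition 6.** $\dim P\ge m+2$.

Suppose instead that $P$ has a realizer consisting of $m+1$ linear extensions. We allow repetitions and treat repeated extensions as distinct members. From now on, "extension" means a member of this realizer. Every task is served by some extension.

### Step 1. Most extensions correspond to colours

Let $\Gamma_u^\varepsilon$ be the set of extensions that serve, on side $\varepsilon$, a task $(s_u,z)$ with $z$ an anchor. An anchor has exactly one seal on each side. Hence, by (R1), for fixed $\varepsilon$ the $m$ nonempty sets $\Gamma_u^\varepsilon$ are pairwise disjoint. At least $m-1$ of them are singletons.

It follows that at least $2(m-1)-(m+1)=m-3$ extensions $L$ satisfy $\{L\}=\Gamma^-_u=\Gamma^+_v$ for some colours $u,v$. Necessarily $u=v$. Otherwise $L$ would serve tasks on both sides of an anchor for $(u,v)$, contrary to (R2).

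Call such a colour $u$ *regular*, and write $L_u$ for its extension. Call the remaining extensions *exceptional*. There are at most four of them.

For a regular colour $u$, we claim:
$$\text{if $L_u$ serves $(x,z)$ on side $\varepsilon$, then $x\in C_u$ or $s_u\in I^\varepsilon(z)$.}\tag{1}$$
Indeed, suppose $x\notin C_u$. By (P1), some anchor $w$ with base $C_u$ on side $\varepsilon$ has $x\notin I^\varepsilon(w)$. The extension $L_u$ serves $(s_u,w)$, so (R1) gives $s_u\in I^\varepsilon(z)$.

Now let $u$ be a regular switch or wire, and fix a side. Consider the eight tasks $(t_u,g)$, where $g$ belongs to the guard family of $u$ on that side. Guards have no seals. So by (1), each of these tasks is served by $L_u$ or by an exceptional extension. If $L_u$ serves at most one of them, then some exceptional extension serves at least two.

No extension serves two such tasks for $u$ and two for another colour $u'$ on the same side. If one did, (P1) would let us choose from them a guard of $u$ omitting $t_{u'}$ and a guard of $u'$ omitting $t_u$. This contradicts (R1).

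Thus, with at most four exceptions per side, $L_u$ serves at least two of the guard tasks of $u$. Discard these at most eight colours. Call the remaining regular colours *good*, and call their extensions good too. All other extensions are *bad*. **There are at most $12$ bad extensions.**

For a good switch or wire $u$, we have:
$$\text{if $L_u$ serves $(x,z)$ on side $\varepsilon$, then $t_u\in I^\varepsilon(z)$.}\tag{2}$$
This is trivial if $x=t_u$. Otherwise, by (P1), $L_u$ serves a guard task $(t_u,g)$ on side $\varepsilon$ with $x\notin I^\varepsilon(g)$, and (R1) applies.

### Step 2. Decoding a mode

A *clause task* is a task $(e_a,z)$ with $z$ a clause. Each clause contains $e_a$ for exactly one $a$. By (R1), an extension serves clause tasks for at most one value of $a$ on each side. The bad extensions therefore account for at most $24$ values. Fix $a\in[25]$ such that no bad extension serves a clause task with letter $e_a$.

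Call a triple $(h,\ell,\varepsilon)$ *marked* if the wire $(h,\ell,a)$ is good and its extension serves a clause task with letter $e_a$ on side $\varepsilon$.

We claim that for all $\ell,h,h',\varepsilon,\varepsilon'$, at least one of $(h,\ell,\varepsilon)$ and $(h',\bar\ell,\varepsilon')$ is marked. Take a clause $z$ with these parameters and our fixed $a$. By (R2), its two clause tasks are served by different good extensions. So one of them, say the one on side $\delta$, is served by a good $L_u$ with $u\ne b_a$.

Clauses have no seals, so (1) shows that $u$ is a wire. By (2), $t_u\in I^\delta(z)$. By (P1), the only wire tags of $z$ are the two placed in its bases. This proves the claim.

Consequently each bit has a literal $\ell$ for which *all* triples $(h,\ell,\varepsilon)$ are marked. Choose such a literal for every bit. These literals define a mode $\mu$, which we fix for the rest of the proof.

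### Step 3. The switches obey the mode

A *relay task* is a task $(o_h,z)$ with $z$ a relay. Call $h$ *spoiled* if a bad extension serves such a task. Each relay contains $o_h$ for exactly one $h$. As in Step 2, (R1) shows that at most $24$ indices are spoiled.

Let $h$ be unspoiled, and let $\ell$ be true in $\mu$. We claim that the switch $(h,\ell)$ is good and that:
$$\text{if $L_{(h,\ell)}$ serves $(h,z)$ on side $\varepsilon$, then $o_h\in I^\varepsilon(z)$.}\tag{3}$$

Take a relay $w$ for the wire $(h,\ell,a)$ and the side $\varepsilon$. Its task $(o_h,w)$ is served by a good extension $L_u$. Relays have no seals, so by (1), $u$ is a switch or wire of index $h$. This index is forbidden for $w$. By (2) and (P1), $u$ is therefore $(h,\ell)$ or $(h,\ell,a)$.

Since $(h,\ell,\varepsilon)$ is marked, the extension of the wire $(h,\ell,a)$ serves a clause task $(e_a,w')$ on side $\varepsilon$. We have $e_a\notin I^\varepsilon(w)$ and $o_h\notin I^\varepsilon(w')$. By (R1), that extension cannot also serve $(o_h,w)$. Hence $u=(h,\ell)$.

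Finally, $h\notin I^\varepsilon(w)$ by (P1). Applying (R1) to $(o_h,w)$ and $(h,z)$ gives (3).

### Step 4. An active code occupies an extension

Say that $z\in M$ *owns* an extension $L$ *on side $\varepsilon$* if, for some code $K$ of $z$ on that side, $L$ serves more than $261$ of the tasks $(h,z)$ with $h\in K$.

**Lemma 7.**

*(a) If $z$ has a code on side $\varepsilon$ that is active in $\mu$, then $z$ owns an extension on side $\varepsilon$.*

*(b) If $z$ owns $L$ on side $\varepsilon$, and $L$ serves $(x,z')$ on that side, then $x\in I^\varepsilon(z)$.*

*(c) An extension has at most one owner on each side.*

*Proof.* (a) Let $K$ be the active code, with trigger $\gamma$, and let $h\in K$ be unspoiled. Suppose that $(h,z)$ is served on side $\varepsilon$ by a good $L_u$ with $s_u\notin I^\varepsilon(z)$.

By (1), $h\in C_u$, so $u$ is a switch $(h,\ell)$. By (2) and (P2), $\ell\in\gamma$, so $\ell$ is true in $\mu$. Now (3) gives $o_h\in I^\varepsilon(z)$, contrary to (P2).

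So each of these at least $\kappa-24$ tasks is served by a bad extension, or by a good $L_u$ with $s_u\in I^\varepsilon(z)$. There are at most $12+225=237$ such extensions. Since $\kappa-24>237\cdot261$, one of them serves more than $261$ of the tasks.

(b) This is trivial if $z'=z$. Otherwise, by (P3), $L$ serves a task $(h,z)$ on side $\varepsilon$ with $h\notin I^\varepsilon(z')$. Apply (R1).

(c) Suppose distinct points $z,z'$ both own $L$ on side $\varepsilon$. By (b), more than $261$ letters of a code of $z'$ lie in $I^\varepsilon(z)$. This contradicts (P3). ∎

### Step 5. Every mode gives a contradiction

If $\mu$ is not valid, then at least $m+2$ alarms have active codes on side $-$. By Lemma 7(a) and (c) they own distinct extensions, which is impossible.

So $\mu$ is valid. Let it select $p_1,p_2$, and use the notation of Section 3.5. For each side $\varepsilon$ and each colour $u$, choose an extension owned by $\rho_u^\varepsilon$ on side $\varepsilon$. For fixed $\varepsilon$ these $m$ extensions are distinct. Let $F^\varepsilon$ be the one remaining extension. We have three facts.

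**(i)** *A selected point $z\in M$ owns $F^-$ on side $-$ and owns $F^+$ on side $+$.*

Indeed, $z$ has an active code on each side and is not one of the rivals $\rho^\varepsilon_u$. Apply Lemma 7(a) and (c).

**(ii)** *If $x^\varepsilon$ is selected, then $F^\varepsilon$ serves every task $(x,w)$ on side $\varepsilon$.*

By (P4), $x\notin I^\varepsilon(\rho_u^\varepsilon)$ for every $u$. By Lemma 7(b), none of the other $m$ extensions can serve such a task.

**(iii)** *If some point of $X^-\cup X^+$ is selected, then $F^-=F^+$.*

Let $x^\varepsilon$ be selected. By (P4), $(x,\rho_u^{-\varepsilon})$ is a task on side $\varepsilon$ for every $u$. By (ii), $F^\varepsilon$ serves it. By (R2), no $\rho_u^{-\varepsilon}$ can then own $F^\varepsilon$ on side $-\varepsilon$. Hence $F^\varepsilon=F^{-\varepsilon}$.

There are four possibilities for the selected pair.

* **Both points lie in $M$.** By (i), both own $F^-$ on side $-$. This contradicts Lemma 7(c).
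* **Exactly one point $z$ lies in $M$.** By (i) and (iii), the extension $F^-=F^+$ serves tasks of $z$ on both sides. This contradicts (R2).
* **The points are $x^\varepsilon$ and $y^\varepsilon$, on the same side.** By (P5), there are $w,w'\in M$ such that $I^\varepsilon(w)$ contains $x$ but not $y$, and $I^\varepsilon(w')$ contains $y$ but not $x$. By (ii), $F^\varepsilon$ serves both $(x,w)$ and $(y,w')$. This contradicts (R1).
* **The points are $x^-$ and $y^+$.** By (P5), some $w$ has $x\in I^-(w)$ and $y\in I^+(w)$. By (ii) and (iii), one extension serves both of these tasks of $w$. This contradicts (R2).

This proves Proposition 6. ∎

**Proof of Theorem 1.** Take $m=d-2$. The poset $P$ has height three and at most $300d^3$ points. For any distinct $p_1,p_2\in P$, Proposition 6, Hiraguchi's theorem and Proposition 5 give
$$m+2\ \le\ \dim P\ \le\ \dim\bigl(P-\{p_1,p_2\}\bigr)+2\ \le\ m+2 .$$
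Equality holds throughout. ∎
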